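# Classification of convex ancient solutions of the Gauss curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the convex ancient solutions of the Gauss curvature flow in every dimension, with no assumption on symmetry, regularity, pinching or asymptotic shape. A noncompact solution is static or a translating soliton. A compact solution sweeps out a region $\Omega\times\mathbb R^m$ with $\Omega$ bounded and convex, and each such region is swept out by exactly one compact solution, up to translations. We also prove that the flow by $\mathcal K^\alpha$ in a cylinder converges to a translator for every $\alpha>1/2$, which answers a question of Choi, Choi and Daskalopoulos.

## 1. Introduction

The Gauss curvature flow moves a convex hypersurface in $\mathbb R^N$, $N=n+1\ge2$, inward with speed equal to its Gauss curvature $\mathcal K$. A solution is *ancient* if it exists for all sufficiently negative times.

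### Previous results

For curves, the convex ancient solutions were classified by Daskalopoulos–Hamilton–Šešum [DHS], Wang [W] and Bourni–Langford–Tinaglia [BLT]. For $n\ge2$ the following was known.

- Closed shrinking solitons are spheres: Andrews [A1] for $n=2$, and Choi–Daskalopoulos and Brendle–Choi–Daskalopoulos in general (see [BCD]).
- Urbas [U] showed that there is exactly one translating soliton over each bounded convex domain $\Omega\subset\mathbb R^n$, up to translation.
- Choi–Choi–Daskalopoulos [CCD1] proved convergence to these translators. In [CCD2] they classified the ancient solutions that are *assumed* to lie in a cylinder $\Omega\times\mathbb R$ with $\Omega$ bounded. For compact solutions they also assumed $\partial\Omega\in C^{1,1}$.
- Choi–Choi–Noh [CCN] constructed a rotationally symmetric ancient "pancake" with flat sides in a slab of $\mathbb R^3$.

### New results

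Because flat sides occur, we work with weak solutions. Let $K\subsetneq\mathbb R^N$ be closed and convex with nonempty interior. Its Gauss curvature measure $\kappa_K(A)$ is the area of the set of outer unit normals at points of $A\cap\partial K$. A **flow** is a decreasing family $K_t$ of such sets, continuous in the local Hausdorff sense, such that
$$|A\cap(K_{t_1}\setminus K_{t_2})|=\int_{t_1}^{t_2}\kappa_{K_t}(A)\,dt\qquad(A\text{ Borel},\ t_1<t_2).\tag{1.1}$$
Smooth complete convex solutions satisfy (1.1). Curvature measures are weakly continuous, so limits of flows with nonempty interior are flows. In particular, the viscosity solutions of [A2, CCD1, CCD2, CCN] are flows. We always extend a flow to its maximal time.

**Theorem A.** *Let $K_t$ be an ancient flow in $\mathbb R^N$, and let $\mathcal D=\operatorname{int}\bigcup_tK_t$. Exactly one of the following holds.*

1. *$K_t$ contains a line and does not move.*
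2. *After a rotation, $K_t$ is Urbas's translating soliton over a bounded convex domain in $\mathbb R^n$.*
3. *$K_t$ is compact. After a rotation, $\mathcal D=\Omega\times\mathbb R^m$, where $1\le m\le N$ and $\Omega\subset\mathbb R^{N-m}$ is a bounded convex domain.*

*For every $m$ and $\Omega$ as in (3) there is a compact ancient flow with $\mathcal D=\Omega\times\mathbb R^m$. It is unique up to translations in time and along $\mathbb R^m$.*

When $m=N$, $\Omega$ is a point. Thus an ancient flow that sweeps out all of space is a shrinking sphere. By uniqueness, every compact ancient flow is $O(m)$-symmetric. In $\mathbb R^3$ the nonstatic solutions are the sphere, the pancake of [CCN] (unique up to similarity), and one oval and one translator for each bounded convex planar domain.

The convergence theorem of [CCD1] covers the flow by $\mathcal K^\alpha$ for $\alpha\ge1$. For $1/2<\alpha<1$ it requires bounds on the total speed and acceleration, and the authors ask whether these can be removed.

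**Theorem B.** *Let $\alpha>1/2$ and let $\Omega\subset\mathbb R^n$ be a bounded convex domain. Let $K_0\ne\overline\Omega\times\mathbb R$ be an unbounded closed convex set asymptotic to $\overline\Omega\times\mathbb R$. Then the viscosity solution of the flow by $\mathcal K^\alpha$ starting at $\partial K_0$ converges locally smoothly, after vertical translation, to the translator over $\Omega$.*

Theorem B has a short independent proof, given in Section 7. Sections 2–6 concern $\alpha=1$ only.

### Method

We use the description of the flow as a mass transport, due to Bogachev–Kolesnikov [BK]. It survives collapse and shows that every blow-down is a weighted Gauss curvature flow in a subspace. Alexandrov reflection forces the weight to be constant. This leads to $\mathcal D=\Omega\times\mathbb R^m$, an analogue of Wang's slab theorem [W].

For uniqueness, we show that the Minkowski deficit of two flows is monotone. A stability inequality near $\Omega\times B^m$ then forces two distinct ancient flows to separate too fast as $t\to-\infty$.

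**Notation.** A *body* is a compact convex set with nonempty interior. It is *smooth* if its boundary is smooth with positive curvature. We write $h_K$ for the support function and $S_K$ for the surface area measure. The uniform probability measure on $S^n$ is $\sigma$, and $\omega_n=|S^n|$. Standard facts about convex bodies are in [S].

## 2. Preliminaries and the noncompact case

Let $X(\nu,t)$ be the point of $K_t$ with outer normal $\nu$; it is unique for almost every normal. Equation (1.1) says that $X$ pushes $\omega_n\,d\sigma\,dt$ forward to Lebesgue measure, and that almost every $X(\nu,t)$ leaves the flow exactly at time $t$.

Suppose $K'\subset K$ are closed convex sets with nonempty interior and $|K\setminus K'|<\infty$. Then they have the same recession cone, and their interiors have the same projection along any recession direction $e$. Indeed, for a ball $B\subset K$ we have $|(B+re)\setminus K'|\to0$, so the centre of $B+re$ is interior to $K'$ for large $r$.

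The total mass of $\kappa_K$ is the solid angle of the polar of the recession cone. It is therefore constant along a flow, and it vanishes exactly when $K$ contains a line.

**Lemma 2.1.** *There is exactly one flow starting from a given $K_0$. It exists for $t<|K_0|/\omega_n$ and is an increasing limit of flows of smooth bodies.*

*Proof.* Let $K_t$ be a flow and $M_t$ a flow of smooth bodies on $[0,t_*]$, with $M_0\subset K_0$. We first show $M_t\subset K_t$, following [BK]. Let $\tau_K,\tau_M\le t_*$ be the exit times, and put $A=\{z\in M_0:\tau_K(z)<\tau_M(z)\}$.

For almost every $(\nu,r)$ with $X_K(\nu,r)\in A$, this point is interior to $M_r$. Then $X_M(\nu,r)\notin K_r$, so $X_M(\nu,r)\in A$. Hence
$$|A\cap\{\tau_K<t\}|\le|A\cap\{\tau_M<t\}|.$$
The second set is contained in the first, and their difference is $M_t\setminus K_t$. So $M_t\subset K_t$.

Now exhaust $K_0$ by smooth bodies. By Tso [T], their flows stay smooth until their volume vanishes. These flows increase to a flow $K'_t$ starting from $K_0$. Any flow $K_t$ from $K_0$ contains $K'_t$, and $|K_0\setminus K_t|=t\,\kappa_{K_0}(\mathbb R^N)=|K_0\setminus K'_t|$. Thus $K_t=K'_t$. ∎

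Chow's Harnack inequality [Ch] says that, for a flow of smooth bodies starting at $t_0$, the function $h_{K_t}(\nu)$ is concave in $(t-t_0)^{1/N}$. By Lemma 2.1 this holds for every flow. Letting $t_0\to-\infty$, every ancient flow satisfies
$$(1-\theta)K_{t_1}+\theta K_{t_2}\subset K_{(1-\theta)t_1+\theta t_2}\qquad(0\le\theta\le1).\tag{2.1}$$

### Proof of Theorem A for noncompact flows

If $K_t$ contains a line, then $\kappa_{K_t}=0$ and the flow is static. Otherwise let $e_N$ be a recession direction. Then $K_t$ is the closed epigraph of a convex function $g(\cdot,t)$ over a convex domain $\Omega\subset\mathbb R^n$ independent of $t$. By (2.1), $g$ is jointly convex in $(x,t)$. By (1.1),
$$\int_\Omega\big(g(x,t_2)-g(x,t_1)\big)dx=c\,(t_2-t_1),\qquad 0<c<\infty .$$

The second differences of $g$ in $t$ are therefore nonnegative with integral zero. So $g(x,t)=g_0(x)+t\,v(x)$. The asymptotic slope of a convex function along parallel rays does not depend on the ray, so $v$ is constant.

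Hence $v|\Omega|=c$, and $\Omega$ is bounded. The recession cone is then a ray, so $c=\omega_n/2$. Now (1.1) gives
$$v|A|=\int_{\partial g_0(A)}(1+|p|^2)^{-N/2}dp\qquad(A\subset\Omega),$$
and $\partial g_0(\Omega)$ has full measure. These properties characterize Urbas's translator [U]. ∎

### Compact ancient flows

From now on we parametrize compact flows by their volume $s$, an affine function of $t$. A compact ancient flow is then an *increasing* family $K_s$, $0<s<\infty$, with $|K_s|=s$. Put the origin in $\bigcap_sK_s$. By (2.1), $h_s=h_{K_s}$ is concave in $s$, and
$$K_s\subset K_{\lambda s}\subset\lambda K_s\qquad(\lambda\ge1).\tag{2.2}$$
The *arrival function* $u(z)=\inf\{s:z\in K_s\}$ is convex, and (1.1) becomes
$$\big(u,\ Du/|Du|\big)_\#\,(dz|_{\mathcal D})=ds\otimes\sigma .\tag{2.3}$$

Suppose $u$ is differentiable at $z$, with $u(z)=s>0$ and $\nu=Du(z)/|Du(z)|$. Convexity gives
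$$h_{s'}(\nu)\le h_s(\nu)+(s'-s)/|Du(z)|\qquad\text{for all }s'>0.\tag{2.4}$$
Let $f=\partial_s^+h_s$, which is nonincreasing in $s$. Then
$$f\,dS_{K_s}=d\sigma\qquad\text{for a.e. }s.\tag{2.5}$$
Indeed, by (2.3) and the coarea formula, the Gauss map pushes $|Du|^{-1}dA$ on $\partial K_s\cap\mathcal D$ to $\sigma$. By (2.4), $|Du|^{-1}=f(\nu)$ whenever $\partial_sh_s(\nu)$ exists. Finally, $f(\nu)=0$ almost everywhere on $\partial K_s\cap\partial\mathcal D$.

Let $\ell(s)=\max_{K_s}|z|$. It is comparable to $W(s)=\int h_s\,d\sigma$. The width $\mathrm w=h_{K_s-K_s}$ satisfies $\int\mathrm w\,dS_{K_s}\le N(N+1)s$, because $K_s-K_s$ lies in a translate of $(N+1)K_s$. Therefore
$$cW\le\Big(\int\sqrt{\mathrm w}\,d\sigma\Big)^2\le\int f\,d\sigma\int\frac{\mathrm w}{f}\,d\sigma\le CsW'.$$
So there are dimensional constants $c,\gamma>0$ with
$$\ell(\lambda s)\ge c\lambda^\gamma\ell(s)\qquad(\lambda\ge1).\tag{2.6}$$

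## 3. Blow-downs

A *blow-down* is a family $L_\lambda=\lim_jK_{\lambda s_j}/\ell(s_j)$, $\lambda>0$, where $s_j\to\infty$. By (2.2), the blow-downs form a nonempty compact set. This set is invariant under the rescalings $L_\lambda\mapsto L_{a\lambda}/\max_{L_a}|z|$.

All the sets $L_\lambda$ of one blow-down span the same subspace $F$, of some dimension $m\ge1$. By (2.6), they shrink to $\{0\}$ as $\lambda\to0$, and their diameters tend to infinity as $\lambda\to\infty$.

Write $E=F^\perp$, $z=(x,y)\in E\times F$ and $\nu=(\xi,\eta)$. Let $\pi$ be the projection onto $F$, let $B_r$ be the closed ball in $F$, and let $\sigma_F$ be the uniform probability measure on its unit sphere. Let $v$ be the arrival function of $L$, and let $\mathcal D'$ be the interior of $\bigcup L_\lambda$ in $F$.

Apply John's theorem to $K_{s_j}-K_{s_j}$. Along a subsequence we obtain linear maps
$$T_j=\big(A_j^{-1}\oplus\ell(s_j)^{-1}I_F\big)O_j$$
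such that $T_jK_{\lambda s_j}$ converges to a body $\hat K_\lambda$ for every $\lambda$. Here $O_j\to I$ are rotations, and $A_j$ is positive symmetric on $E$ with $\|A_j\|=o(\ell(s_j))$. Clearly $\pi\hat K_\lambda=L_\lambda$. Let $\hat u$ and $\hat{\mathcal D}$ be the arrival function and swept region of $\hat K$.

**Lemma 3.1.** *For any such maps $T_j$, we have $\hat u(x,y)=v(y)$ on $\hat{\mathcal D}$. There is a function $\rho>0$ on $\mathcal D'$, with $\rho^{1/N}$ concave, such that $\mu=\rho\,dy$ satisfies*
$$\big(v,\ Dv/|Dv|\big)_\#\,\mu=d\lambda\otimes\sigma_F.\tag{3.1}$$

*Proof.* The convex functions $u\circ T_j^{-1}/s_j$ converge to $\hat u$ locally uniformly on $\hat{\mathcal D}$, so their gradients converge almost everywhere. Also $D\hat u\ne0$ almost everywhere, since $|\hat K_\lambda|=\lambda|\hat K_1|$.

The map $T_j$ sends a normal $\nu$ to the direction of $T_j^{-T}\nu$. This direction tends to $(0,\eta/|\eta|)$ whenever $\eta\neq0$. Passing to the limit in (2.3) gives
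$$(\hat u,D\hat u/|D\hat u|)_\#dz=|\hat K_1|\,d\lambda\otimes\sigma_F .$$
In particular $D_x\hat u=0$, which gives the first claim. Take $\rho(y)=|\hat{\mathcal D}\cap(E+y)|/|\hat K_1|$. The concavity follows from the Brunn–Minkowski inequality. ∎

A positive concave function is nondecreasing along rays. So $\rho$ is nondecreasing in every recession direction of $\mathcal D'$, and it is constant if $\mathcal D'=F$.

The next lemma adapts Caffarelli's localization argument [Ca] to a degenerate weight; compare [JS].

**Lemma 3.2.** *Let $m\ge2$. For almost every $\lambda$ and every unit recession direction $e$ of $\mathcal D'$, the function $\phi(p)=h_{L_\lambda}(p+e)$ is strictly convex on $F\cap e^\perp$.*

*Proof.* By (3.1) and the coarea formula, for almost every $\lambda$ the Gauss map pushes $\rho|Dv|^{-1}dA$ on $\partial L_\lambda\cap\mathcal D'$ to $\sigma_F$. Fix such a $\lambda$.

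Inequality (2.4) also holds for $v$, and $h_{L_{\lambda'}}(\nu)\to\infty$ as $\lambda'\to\infty$ when $\nu\cdot e>0$. Hence $|Dv|$ is bounded above and below at the points of $\partial L_\lambda$ whose normal lies in a given compact subset of $\{\nu\cdot e>0\}$.

Write the top of $L_\lambda$ as a concave graph $q+g(q)e$ over its projection $P$, and put $\bar\rho(q)=\rho(q+g(q)e)$. Since $\rho$ is nondecreasing in the direction $e$, the function $\bar\rho^{1/N}$ is concave on $\operatorname{int}P$. The measure $\bar\mu=\bar\rho\,dq$ on $P$ therefore satisfies
$$\bar\mu\big(\theta A+(1-\theta)q\big)\ge\theta^{N+m-1}\bar\mu(A)\qquad(q\in P,\ 0<\theta<1).\tag{3.2}$$
Moreover, $\bar\mu(\partial\phi(A))$ is comparable to $|A|$ for Borel sets $A$ in any fixed bounded set. Subtracting an affine function from $\phi$ only translates $P$ and $\bar\mu$; we make these translations without changing notation.

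Suppose $\phi$ is not strictly convex. We may assume $\phi\ge0$ and that $Y=\{\phi=0\}$ has more than one point. Since $P$ has interior, $Y$ contains no line, so it has an exposed point. Take this point as the origin. Choose a linear function $p_1$ that is negative on $Y\setminus\{0\}$ and equals $-1$ somewhere on $Y$.

Put $\psi=\phi-\varepsilon(p_1+1)$ and $\Sigma=\{\psi\le0\}$. As $\varepsilon\downarrow0$, the sets $\Sigma$ decrease to the compact set $Y\cap\{p_1\ge-1\}$. So for small $\varepsilon$ they are uniformly bounded, $\min_\Sigma p_1=-1$, and $\delta:=\max_\Sigma p_1\to0$. Also $\psi(0)=-\varepsilon$, and $\psi\ge-2\varepsilon$ on $\Sigma$. Using polar bodies, set
$$Q=\varepsilon\Sigma^\circ,\qquad Q_0=\varepsilon(\Sigma-\Sigma)^\circ\subset Q .$$
For $q\in Q$, the function $\psi(p)-q\cdot p$ attains its minimum over $\Sigma$ in the interior. Hence $Q\subset\partial\psi(\Sigma)\subset P$.

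Let $\Sigma'$ be $\Sigma$ contracted by $1/2$ about its centroid. Then $\Sigma'+\frac1{2m}(\Sigma-\Sigma)\subset\Sigma$, so $\partial\psi(\Sigma')\subset4mQ_0$. By (3.2),
$$0<\bar\mu(Q)\le C|\Sigma|\le C\bar\mu(4mQ_0)\le C\bar\mu(Q_0),$$
with constants independent of $\varepsilon$.

On the other hand, $q_*=(\varepsilon/\delta)Dp_1$ lies in $Q$. So $Q$ contains the sets $\frac12Q_0+\tau q_*$ for $0\le\tau\le\frac12$. Two of these are disjoint when their parameters differ by more than $\delta$. By (3.2), each has measure at least $c\bar\mu(Q_0)$. Thus $\bar\mu(Q)\ge c\delta^{-1}\bar\mu(Q_0)$, a contradiction. ∎

**Lemma 3.3.** *If $\overline{\mathcal D'}$ is a cone $\mathcal C$ with vertex $0$, then $\mathcal C=F$.*

*Proof.* Suppose $\mathcal C\ne F$. The interior of $\mathcal C$ meets its dual cone, since otherwise a separating vector $a$ would lie in the dual cone and satisfy $a\cdot a\le0$. So there is a unit vector $e\in\operatorname{int}\mathcal C$ with $\mathcal C\subset\{y\cdot e\ge0\}$. Fix $\lambda_0$ as in Lemma 3.2; if $m=1$, fix any $\lambda_0$.

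*Starting the reflection.* At a point of $L_{\lambda_0}\cap e^\perp$, the vector $-e$ is a normal. We claim that no normal $\nu$ there satisfies $\nu\cdot e\ge0$.

The case $\nu=e$ is impossible because $L_{\lambda_0}$ has interior in $F$. In any other case, $h_{L_{\lambda_0}}$ is linear on the two-dimensional cone spanned by $\nu$ and $-e$. For small $\delta>0$, the vector $e'=e+\delta\nu$ lies in $\mathcal C$ and satisfies $\nu\cdot e'>0$. This contradicts Lemma 3.2 for the direction of $e'$.

So $e$ points into the interior of $L_{\lambda_0}$ at every point of $L_{\lambda_0}\cap e^\perp$. By compactness, there is $\delta>0$ such that $y+\delta e\in L_{\lambda_0}$ for all $y\in L_{\lambda_0}$ near this face. Fix a small $c>0$, let $H=\{y\cdot e<c\}$, and let $y^*$ be the reflection of $y$ in $\partial H$. Then
$$(L_{\lambda_0}\cap H)^*\subset L_{\lambda_0},\qquad\rho(y^*)\ge\rho(y)\ \text{ on }\mathcal D'\cap H .$$

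*Propagating the reflection.* Let $X(\nu,\lambda)$ be the support point of $L_\lambda$, and let $\nu^*=\nu-2(\nu\cdot e)e$. By (3.1), the map $\Psi:X(\nu,\lambda)\mapsto X(\nu^*,\lambda)$ is defined almost everywhere and preserves both $\mu$ and $v$. Put
$$A=\{y\in\mathcal D'\cap H:\ v(y)<v(y^*)\le\lambda_0\}.$$

For almost every $y\in A$, write $y^*=X(\nu,\lambda)$ and $y'=\Psi(y^*)$. Since $y\in\operatorname{int}L_\lambda$, we have $\nu\cdot e>0$ and $\nu^*\cdot(y'-y)>0$. Therefore
$$\nu\cdot(y')^*>\nu\cdot y^*=h_{L_\lambda}(\nu)\ge\nu\cdot y' .$$
It follows that $y'\in H$ and $(y')^*\notin L_\lambda$, so $y'\in A$. Thus $\Psi(A^*)\subset A$ up to a null set. For every $\tau$ we obtain
$$\mu\{y\in A:v(y^*)>\tau\}\le\mu(A^*\cap\{v>\tau\})\le\mu(A\cap\{v>\tau\}).$$
Hence $\{y\in A:v(y)\le\tau<v(y^*)\}$ is null. Taking the union over rational $\tau$, we see that $A$ is null.

Consequently $(L_\lambda\cap H)^*\subset L_\lambda$ for all $\lambda\le\lambda_0$. In particular $2ce=0^*$ lies in every $L_\lambda$, although these sets shrink to $\{0\}$. ∎

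**Proposition 3.4.** *Let $m$ be the least dimension of a blow-down. Every blow-down of dimension $m$ is $L_\lambda=B_{\lambda^{1/m}}$ in some $m$-plane.*

*Proof.* Dimension is lower semicontinuous, so the set $\mathcal L$ of $m$-dimensional blow-downs is compact. Let $\mathcal C(L)$ be the closed cone generated by $L_1$. Its solid angle $\sup_r\mathcal H^m(rL_1\cap\{|z|\le1\})$ is lower semicontinuous on $\mathcal L$. Choose $L\in\mathcal L$ minimizing it.

Let $L'\in\mathcal L$ be a limit of rescalings of $L$ with $a\to\infty$. Then $L'_1$ lies in the recession cone of $\overline{\mathcal D'}$. Together with (2.2), this gives
$$\mathcal C(L')\subset\overline{\mathcal D'}\subset\mathcal C(L).$$
By minimality these sets coincide, and by Lemma 3.3 they equal $F$. The minimal solid angle is thus the full one, so every $L\in\mathcal L$ is a minimizer. Hence every $L\in\mathcal L$ has $\mathcal D'=F$, constant $\rho$, and $0\in\operatorname{int}_FL_1$.

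If $m=1$, the conclusion now follows directly from (3.1). For $m\ge2$ we use Firey's entropy [F]:
$$\operatorname{Ent}(L_\lambda)=\int\log h\,d\sigma_F-\frac1m\log|L_\lambda|,\qquad h=h_{L_\lambda}.$$
It is scale invariant and continuous on $\mathcal L$. As in (2.5), $\rho f\,dS=d\sigma_F$, so $\int(h/f)\,d\sigma_F\le m\lambda$. By Cauchy–Schwarz,
$$\frac d{d\lambda}\operatorname{Ent}(L_\lambda)=\int\frac fh\,d\sigma_F-\frac1{m\lambda}\ge0 .$$

If the entropy is constant, then $h\,dS$ is a multiple of $\sigma_F$ for almost every $\lambda$. Since $h>0$, Caffarelli's regularity theory for the Minkowski problem [Ca] shows that $L_\lambda$ is a smooth body. Its Gauss curvature is proportional to $h$, so it is a centred ball by [BCD] (by [AL] for curves).

For any $L\in\mathcal L$, limits of rescalings with $a\to0$ or $a\to\infty$ have constant entropy, so they are balls. The monotone function $\operatorname{Ent}(L_\lambda)$ therefore has equal limits at both ends and is constant. The radii are determined by $|L_\lambda|=\lambda|L_1|$. ∎

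## 4. The swept region, and existence

We need an estimate for slices. Let $\mathbb R^N=E\times F$ with $k=\dim E\ge1$ and $m=\dim F$. Write $K^y=\{x:(x,y)\in K\}$. If $B_r\subset\pi K$, put
$$\Phi(K,r)=\frac1{|B_r|}\int_{B_r}|K^y|^{1/k}dy .$$
The integrand is concave. So $\Phi(K,r)$ is nonincreasing in $r$, and $\Phi(K,r)\le|K^0|^{1/k}$. If $B_{2r}\subset\pi K$, then also $|K^0|^{1/k}\le2\Phi(K,r)$.

Consider any compact flow on $[s,2s]$, not necessarily ancient. If all its normals at points with $|y|\le r$ satisfy $|\eta|\le\delta$, then (1.1) gives
$$\int_{B_r}\big(|K_{2s}^y|-|K_s^y|\big)dy\le s\,\sigma\{|\eta|\le\delta\}\le Cs\delta^m.\tag{4.1}$$
Suppose $K_{2s}\subset\{|x|\le b\}$ and $B_{2r}\subset\pi K_s$. Such normals then satisfy $2r|\eta|-b\le h_s(\nu)\le b+r|\eta|$, so we may take $\delta=2b/r$. Jensen's inequality gives
$$\Phi(K_{2s},r)\le\Phi(K_s,r)+C\big(s\,b^mr^{-2m}\big)^{1/k}.\tag{4.2}$$

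**Proposition 4.1.** *A compact ancient flow sweeps out $\mathcal D=\Omega\times F$, with $\Omega\subset E$ bounded and $m=\dim F\ge1$. Put*
$$Z=\overline\Omega\times B_1,\qquad R(s)=(s/|Z|)^{1/m},\qquad T_s(x,y)=(x,y/R(s)).$$
*Then, as $s\to\infty$,*
$$T_sK_s\to Z,\tag{4.3}$$
$$\big|(\Omega\times B_{\beta R(s)})\setminus K_s\big|\to0\qquad\text{for every }0<\beta<1.\tag{4.4}$$

*Proof.* Let $m$ be as in Proposition 3.4. If $m=N$, that proposition gives all the claims. Assume $m<N$.

*Step 1: all blow-downs agree.* Define
$$b_i(s)=\min_{\dim V=i-1}\ \max_{z\in K_s}\operatorname{dist}(z,V),\qquad1\le i\le N,$$
where $V$ ranges over linear subspaces. Each $b_i$ is nondecreasing. By John's theorem, $\prod_ib_i(s)$ is comparable to $s$ with dimensional constants. Put $b=b_{m+1}$ and $\varepsilon=b/\ell$, so that $\liminf_{s\to\infty}\varepsilon(s)=0$.

Suppose $s_j\to\infty$ and $\varepsilon(s_j)\to0$. By Proposition 3.4, $b_i(\lambda s_j)/\ell(s_j)\to\lambda^{1/m}$ for $i\le m$. Comparing the products, we get, for each $\lambda\ge1$,
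$$\ell(\lambda s_j)/\ell(s_j)\to\lambda^{1/m},\qquad\limsup_j b(\lambda s_j)/b(s_j)\le C_N.\tag{4.5}$$
Fix $\Lambda$ with $C_N\Lambda^{-1/m}<1/2$. Then $\varepsilon(\Lambda s)\le\varepsilon(s)/2$ whenever $s$ is large enough and $\varepsilon(s)$ is small enough. Also $\varepsilon(\lambda s)\le\lambda\varepsilon(s)$ by (2.2). Hence $\varepsilon(s)\to0$, and (4.5) holds along every sequence. It follows that
$$\ell(s)=s^{1/m+o(1)},\qquad b(s)=s^{o(1)}.$$

Let $F_s$ be an $m$-plane attaining $b(s)$. For large $s$, the projection of $K_s$ onto $F_s$ contains the ball of radius $\ell(s)/2$. So the angle between $F_s$ and $F_{2s}$ is at most $Cb(2s)/\ell(s)=s^{-1/m+o(1)}$. Summing over dyadic $s$, we find a fixed plane $F$ such that
$$K_s\subset\{|x|\le s^{o(1)}\},\qquad K_s/\ell(s)\to B_1\subset F .$$
In particular, $F$ lies in the recession cone of $\mathcal D$. So $\mathcal D=\Omega\times F$ for a convex domain $\Omega\subset E$.

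*Step 2: $\Omega$ is bounded.* By (4.2) and monotonicity in $r$,
$$\Phi\big(K_{2s},\ell(2s)/4\big)\le\Phi\big(K_s,\ell(s)/4\big)+s^{-1/k+o(1)}.$$
The errors are summable over dyadic $s$, so $|K_s^0|$ is bounded. Thus $|\Omega|<\infty$, and $\Omega$ is bounded.

*Step 3: proof of (4.3).* Apply Lemma 3.1 with $A_j=I$ and $O_j=I$. The limit bodies lie in $\overline\Omega\times F$, contain $\overline\Omega\times\{0\}$, and project onto $B_{\lambda^{1/m}}$. Hence $\hat{\mathcal D}=\Omega\times F$, and the lemma gives $\hat K_1=Z$. Comparing volumes gives $\ell(s)/R(s)\to1$, which proves (4.3).

*Step 4: proof of (4.4).* Move the origin along $E$ so that $0\in\Omega$, and write $R=R(s)$. Let $\nu$ be a normal of $K_{s'}$, $s'\ge s$, at a point with $|y|\le\beta R$. By (4.3),
$$(1-o(1))\big(h_\Omega(\xi)+R|\eta|\big)\le h_s(\nu)\le h_\Omega(\xi)+\beta R|\eta| .$$
So $|\eta|=o(1/R)$. Also $|K_s^y|\ge|\Omega|/2$ on $B_{\beta R}$ for large $s$. Now (4.1) gives
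$$\Phi\big(K_{2s},\beta R(2s)\big)\le\Phi\big(K_s,\beta R(s)\big)+o(1/s).$$
The left side tends to $|\Omega|^{1/k}$. Summing over $s,2s,4s,\dots$ gives $|\Omega|^{1/k}-\Phi(K_s,\beta R)=o(1/s)$. Since $|B_{\beta R}|\le Cs$, this proves (4.4). ∎

**Proposition 4.2.** *Every region $\Omega\times\mathbb R^m$ in Theorem A(3) is swept out by a compact ancient flow.*

*Proof.* For $m=N$, take the shrinking sphere. Otherwise, let $K^j_s$, $0<s\le2^j$, be the flow with $K^j_{2^j}=\overline\Omega\times B_{R(2^j)}$. It is $O(m)$-invariant by Lemma 2.1. Hence $\pi K^j_s$ is a ball $B_{r_j(s)}$, and $r_j(s)\ge R(s)$ by comparing volumes.

Apply (4.2) with $r=R(s)/2$ and sum over dyadic scales. For dyadic $s\le2^j$,
$$|(K^j_s)^0|^{1/k}\ge\Phi\big(K^j_s,R(s)/2\big)\ge|\Omega|^{1/k}-Cs^{-1/k},\tag{4.6}$$
with $C$ independent of $j$.

The body $K_s^j$ contains its central slice and a ball $\{x_0\}\times B_{r_j(s)}$, so it contains their Minkowski average. Therefore $s\ge2^{-N}|(K_s^j)^0|\,|B_{r_j(s)}|$. By (4.6), $r_j(s)\le CR(s)$ for large dyadic $s$.

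A subsequence thus converges for every rational $s$. By monotonicity and $|K^j_s|=s$, it converges for every $s$. The limit is a compact ancient flow in $\overline\Omega\times\mathbb R^m$. Its projections exhaust $\mathbb R^m$, and by (4.6) its central slices exhaust $\Omega$. So it sweeps out $\Omega\times\mathbb R^m$. ∎

## 5. A stability inequality near $\Omega\times B^m$

For bodies $K,L$ of equal volume, define the *Minkowski deficit*
$$\Delta(K,L)=\int(h_K-h_L)\,(dS_L-dS_K)=\int h_K\,dS_L+\int h_L\,dS_K-2N|K| .$$
It is unchanged when either body is translated. By Minkowski's first inequality, $\Delta\ge0$, with equality exactly for translates.

Let $Z=\overline\Omega\times B_1$ with $0\in\Omega$, and let $k=N-m\ge0$. If $k=0$, we set $|\Omega|=1$.

**Proposition 5.1.** *Let $K_j,L_j\to Z$ be bodies with $|K_j|=|L_j|$, $\int_{K_j}y=\int_{L_j}y$ and $\Delta_j=\Delta(K_j,L_j)>0$. Assume that*
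$$\big|(K_j\triangle L_j)\cap\{|y|<\beta\}\big|=o(\Delta_j^{1/2})\qquad\text{for every }\beta<1.\tag{5.1}$$
*Let $\chi\ge0$ be continuous on $S^n$, with $\chi=1$ on $S^n\cap F$. Put $w_j=h_{K_j}-h_{L_j}$ and*
$$I_j=\int\chi\,(w_j)_+^2\,dS_{K_j}+\int\chi\,(w_j)_-^2\,dS_{L_j}.$$
*Then $\limsup_jI_j/\Delta_j\le1/(m+1)$.*

*Proof.* All quantities are continuous in the Hausdorff metric, so we may assume the bodies are smooth. A small dilation and translation restore the two constraints after smoothing. We suppress $j$ and pass to subsequences freely.

*Step 1: reduction to one function.* For $0\le t\le1$, let $M_t=(1-t)L+tK$, with radial function $r_t$. Define functions on $S^n$, extended homogeneously of degree zero, by
$$\zeta_t=\partial_t\log r_t,\qquad\bar\zeta=\log(r_1/r_0)=\int_0^1\zeta_t\,dt .$$
At a point of $\partial M_t$ with normal $\nu$, we have $\zeta_t=w(\nu)/h_{M_t}(\nu)$. So $\zeta_t\to0$ uniformly as $j\to\infty$. Since $r_t$ is concave in $t$, $\zeta_t$ is nonincreasing in $t$.

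Put $\varepsilon^2=\Delta+\|\bar\zeta\|_{L^2}^2$. The volume $V(t)=|M_t|$ satisfies $V'=\int w\,dS_{M_t}=\int_{S^n}\zeta_tr_t^N$. Hence $\Delta=V'(0)-V'(1)$, and
$$\int(\zeta_0-\bar\zeta)r_0^N+\int(\bar\zeta-\zeta_1)r_1^N=\Delta+\int\bar\zeta\,(r_1^N-r_0^N)\le C\varepsilon^2 .$$
Both integrands on the left are nonnegative and tend to zero uniformly. Therefore
$$\sup_t\|\zeta_t-\bar\zeta\|_{L^2}=o(\varepsilon).\tag{5.2}$$

Choose $t$ with $\Delta=-V''(t)$, and put $M=M_t$, $h=h_M$ and $\zeta=\zeta_t/\varepsilon$. We have
$$V''=\int_{S^n}w\,\operatorname{cof}(\nabla^2h+hI):(\nabla^2w+wI),$$
and the cofactor tensor is divergence free. Substitute $w=h\zeta_t$ and integrate by parts. This gives Hilbert's form of the second variation (see [KM]):
$$\frac\Delta{\varepsilon^2}=\mathcal Q-n\int_{\partial M}\zeta^2h\,dA,\qquad\mathcal Q=\int_{\partial M}h^2\,\mathrm{II}^{-1}(\nabla\zeta,\nabla\zeta)\,dA .\tag{5.3}$$
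Here $\mathrm{II}$ is the second fundamental form, and $\nabla$ now denotes the gradient on $\partial M$. By (5.2), both $\int\zeta^2dA$ and $\mathcal Q$ are bounded.

*Step 2: compactness.* Let $H=\operatorname{tr}\mathrm{II}$. Then $|\nabla\zeta|^2\le H\,\mathrm{II}^{-1}(\nabla\zeta,\nabla\zeta)$. The tangential position vector $z^\top$ has divergence $n-hH$. So $\int H\,dA\le C$, and
$$\int hH\zeta^2=n\int\zeta^2+2\int\zeta\,z^\top\!\cdot\nabla\zeta\le C+C\Big(\int H\zeta^2\Big)^{1/2}\mathcal Q^{1/2}.$$
Thus $\int H\zeta^2\le C$. By Cauchy–Schwarz, $\int\big(|\nabla\zeta|+|\nabla(\zeta^2)|\big)dA\le C$.

The radial projections $\partial M\to S^n$ are uniformly bi-Lipschitz. So $\zeta$ and $\zeta^2$ are bounded in $W^{1,1}(S^n)$, hence precompact in $L^1$. It follows that $\zeta\to\zeta_\infty$ strongly in $L^2$, with $\zeta_\infty\in BV$. By (5.2), also $\bar\zeta/\varepsilon\to\zeta_\infty$ in $L^2$.

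*Step 3: a lower bound for $\mathcal Q$.* Let $G_M$ be the gauge function of $M$, and let $U$ be a continuous vector field, homogeneous of degree one. On $\partial M$, the field $\tau=U-h^{-1}(U\cdot\nu)z$ is tangent. By homogeneity,
$$\tau\cdot\nabla\zeta=U\cdot D\zeta,\qquad\mathrm{II}(\tau,\tau)=h\,D^2G_M(U,U).$$
Fix $\phi\in C_c(0,\infty)$ with $\int\phi(r)r^{N-1}dr=1$. Completing the square and using polar coordinates,
$$\mathcal Q\ge\int_{\partial M}\big(2h\,\tau\cdot\nabla\zeta-\mathrm{II}(\tau,\tau)\big)dA=\int_{\mathbb R^N}\Big(2U\cdot D\zeta-\frac{D^2G_M(U,U)}{G_M}\Big)\phi(G_M)\,dz .$$

The gauges converge locally uniformly to $G=\max(G_\Omega(x),|y|)$. The derivatives $D\zeta$ and $D^2G_M$ converge weakly as measures away from the origin. Passing to the limit and using homogeneity again,
$$\liminf\mathcal Q\ge N\int_{\{0<G<1\}}\Big(2U\cdot D\zeta_\infty-\frac{D^2G(U,U)}{G}\Big).\tag{5.4}$$

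*Step 4: the form of the limit.* On the cone $\Gamma=\{|y|>G_\Omega(x)\}$ we have $G=|y|$. Take $U$ supported in $\Gamma$ with values in $E$. The quadratic term in (5.4) then vanishes, and $U$ can be multiplied by any constant. Hence $D_x\zeta_\infty=0$ in $\Gamma$.

By (5.1), $\bar\zeta/\varepsilon\to0$ in $L^1$ on the set of directions through $\partial\Omega\times B_\beta$, for every $\beta<1$. So $\zeta_\infty=0$ almost everywhere outside $\Gamma$. Therefore
$$\zeta_\infty=\varphi(y/|y|)\,\mathbf 1_\Gamma\qquad\text{for some }\varphi\in L^2(S^{m-1}).$$

Write the equalities of volumes and of $y$-moments in polar coordinates, divide by $\varepsilon$, and pass to the limit. This shows that $\varphi$ is orthogonal to constants and to linear functions. Put $J=|\Omega|\int_{S^{m-1}}\varphi^2$. Then $\int_{\partial M}\zeta^2h\,dA\to J$.

*Step 5: the constant.* For smooth $\psi$ on $S^{m-1}$, use $U=(0,\ \psi\,y+|y|\nabla\psi)$ in (5.4), with $\psi$ and $\nabla\psi$ evaluated at $y/|y|$. Only $y$-derivatives occur, so we may compute on each slice $x=\text{const}$.

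Let $a=G_\Omega(x)<1$, with $a=0$ if $k=0$. On this slice, $G=\max(a,|y|)$ and $\zeta_\infty=\varphi\mathbf 1_{\{|y|>a\}}$. Including the singular parts on $\{|y|=a\}$, the slice contributes
$$\frac{1-a^m}m\int_{S^{m-1}}\big(2\nabla\varphi\cdot\nabla\psi-|\nabla\psi|^2\big)+a^m\int_{S^{m-1}}\big(2\varphi\psi-\psi^2\big),$$
where $\nabla\varphi$ is a distribution. Since $\int_\Omega a^m\,dx=k|\Omega|/N$, we obtain
$$\liminf\mathcal Q\ge|\Omega|\int_{S^{m-1}}\Big(2\nabla\varphi\cdot\nabla\psi-|\nabla\psi|^2+k(2\varphi\psi-\psi^2)\Big).$$

Take for $\psi$ the partial sums of the spherical harmonic expansion of $\varphi$. Only degrees at least two occur, and their eigenvalues are at least $2m$. (If $m=1$, then $\varphi=0$.) Hence $\liminf\mathcal Q\ge(2m+k)J$. Since $n=m+k-1$, (5.3) gives
$$\liminf\Delta/\varepsilon^2\ge(m+1)J.\tag{5.5}$$

*Step 6: conclusion.* At a point of $\partial K$ with normal $\nu$, we have $h_L(\nu)\ge e^{-\bar\zeta}h_K(\nu)$, so $w_+\le h_K\bar\zeta_+$. Similarly $w_-\le h_L\bar\zeta_-$ on $\partial L$.

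In the radial parametrization, the normals of $K$ and $L$ converge almost everywhere to those of $Z$. On $\Omega\times S^{m-1}$ we have $\chi=h_Z=1$. Therefore $\limsup I/\varepsilon^2\le J$.

If $J>0$, the proposition follows from (5.5). If $J=0$, then $\zeta_\infty=0$, so $\Delta/\varepsilon^2\to1$ and $I/\Delta\to0$. ∎

## 6. Uniqueness

**Lemma 6.1.** *For two compact flows parametrized by volume, $\Delta(K_s,L_s)$ is nondecreasing in $s$.*

*Proof.* First consider smooth flows. Put $Q_K=\nabla^2h_K+h_KI$ on $S^n$, so that $\partial_sh_K=(\omega_n\det Q_K)^{-1}$. The matrix $B=Q_L^{-1}Q_K$ has positive eigenvalues. By the symmetry of mixed volumes and the arithmetic–geometric mean inequality,
$$\frac d{ds}\int h_K\,dS_L=\int\big(\det B^{-1}+\operatorname{tr}B\big)d\sigma\ge N .$$
So $\int h_K\,dS_L-Ns$ is nondecreasing. This passes to general flows by Lemma 2.1. Exchange $K$ and $L$ and add. ∎

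When one flow is a sphere, this is the Gauss curvature flow proof of the isoperimetric inequality; see [Ko].

**Lemma 6.2.** *Let $L\subset P$ and $L'$ be bodies, and let $\mathcal U=\{h_{L'}<\frac12(h_L+h_P)\}\subset S^n$. Then*
$$\int_{\mathcal U}(h_P-h_L)\,dS_L\le N2^N|P\setminus L'| .$$

*Proof.* Since $\mathcal U$ is defined by a strict inequality, approximation reduces the claim to smooth bodies with $L\subset\operatorname{int}P$. Let $X_L,X_P$ be the inverse Gauss maps. The map $(\nu,t)\mapsto(1-t)X_L(\nu)+tX_P(\nu)$ is injective, with Jacobian at least $(1-t)^n(h_P-h_L)\det Q_L$. It sends $\mathcal U\times[\frac12,1]$ into $P\setminus L'$. Integrate over this set. ∎

### Completion of the proof of Theorem A

Let $K_s$ and $L_s$ be compact ancient flows that both sweep out $\Omega\times F$, with $0\in\Omega$. Write $\Delta(s)=\Delta(K_s,L_s)$.

If $\Delta\equiv0$, then $K_s=L_s+a(s)$ for some vectors $a(s)$. By Lemma 2.1, $a$ is constant. Since $\Omega$ is bounded, $a\in F$, as required.

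Otherwise, Lemma 6.1 gives $\Delta(s)\ge\Delta_0>0$ for large $s$. We derive a contradiction. Write $R=R(s)$, and for $a\in F$ put
$$w_a=h_{K_s}-h_{L_s}-a\cdot\nu .$$
For a constant $\theta>0$ to be chosen, split the sphere into
$$\mathcal B_s=\{R|\eta|<\theta\},\qquad\mathcal G_s=\{R|\eta|\ge\theta\}.$$

*Step 1: the normals in $\mathcal B_s$ contribute little.* Let $P=\overline\Omega\times B_{2R}$, and apply Lemma 6.2 with $L=L_s$ and $L'=L_{4^ms}$. By (4.4), $|P\setminus L'|\to0$. Outside $\mathcal U$, concavity in $s$ gives
$$h_P-h_L\le2(h_{L'}-h_L)\le2\cdot4^m\,s f_L .$$
By (2.5), for almost every large $s$,
$$\int_{\mathcal B_s}(h_P-h_{L_s})\,dS_{L_s}\le Cs\,\sigma(\mathcal B_s)+o(1)\le C\theta^m+o(1),$$
with $C$ independent of $\theta$. The same bound holds for $K_s$.

If $|a|\le R/2$ and $s$ is large, then $K_s-a$ and $L_s+a$ lie in $P$. So $w_a\le h_P-h_{L_s}$ and $-w_a\le h_P-h_{K_s}$. Hence
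$$\int_{\mathcal B_s}w_a\,(dS_{L_s}-dS_{K_s})\le C\theta^m+o(1).$$
Fix $\delta>0$ with $(1-\delta)(m+1)>m$. Then fix $\theta$ so small that, for almost every large $s$,
$$\int_{\mathcal G_s}w_a\,(dS_{L_s}-dS_{K_s})\ge(1-\delta)\Delta(s)\qquad(|a|\le R/2).\tag{6.1}$$

*Step 2: an energy.* By (4.3), both flows satisfy
$$h_{\lambda s}(\nu)=h_\Omega(\xi)+\lambda^{1/m}R|\eta|+o(|\xi|+R|\eta|),$$
uniformly in $\nu$ and in $\lambda\in[\frac12,2]$. On $\mathcal G_s$ the error is $o(R|\eta|)$. Concavity in $\lambda$ lets us differentiate this expansion at $\lambda=1$. So, uniformly on $\mathcal G_s$,
$$f_K,\ f_L=(1+o(1))\frac{R|\eta|}{ms},\qquad w_0=o(R|\eta|).\tag{6.2}$$

For large $s$, define
$$\mathcal E(s)=\min_{a\in F}\int w_a^2\,W_s\,d\sigma,\qquad W_s=\frac{\mathbf 1_{\mathcal G_s}}{f_Kf_L}.$$
By (6.2),
$$\mathcal E(s)=o(s^2),\tag{6.3}$$
and the minimizer $a(s)$ satisfies $|a(s)|=o(R)$.

The weight $W_s$ is nondecreasing in $s$, because $\mathcal G_s$ grows and the speeds are nonincreasing. Thus, for $s'<s$ and $a=a(s)$,
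$$\mathcal E(s)-\mathcal E(s')\ge\int\big(w_a(s)^2-w_a(s')^2\big)W_{s'}\,d\sigma .$$
It follows that $\mathcal E$ is locally the sum of a Lipschitz function and a nondecreasing function. So lower bounds for its almost everywhere derivative may be integrated.

Divide by $s-s'$ and let $s'\uparrow s$. By dominated convergence, (2.5) and (6.1), for almost every large $s$,
$$\mathcal E'(s)\ge2\int_{\mathcal G_s}w_a\frac{f_K-f_L}{f_Kf_L}\,d\sigma=2\int_{\mathcal G_s}w_a\,(dS_{L_s}-dS_{K_s})\ge2(1-\delta)\Delta(s).\tag{6.4}$$
In particular $\mathcal E(s)>0$ for large $s$.

*Step 3: the deficit controls the energy.* Now choose $a\in F$ so that $K_s$ and $L_s+a$ have the same $y$-moments. By (4.3), $|a|=o(R)$. The bodies $\tilde K=T_sK_s$ and $\tilde L=T_s(L_s+a)$ converge to $Z$, and
$$\Delta(\tilde K,\tilde L)=R^{-m}\Delta(s)\ge R^{-m}\Delta_0 .$$
By (4.4), $|(\tilde K\triangle\tilde L)\cap\{|y|<\beta\}|=o(R^{-m})$ for every $\beta<1$. So Proposition 5.1 applies along every sequence $s\to\infty$. We use it with $\chi=1/\max(|\eta|,\theta|\xi|)$, and call the resulting integral $I(s)$.

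For a function $\Psi$ homogeneous of degree one,
$$\int\Psi\,dS_{K_s}=R^m\int\Psi(\xi,\eta/R)\,dS_{\tilde K},$$
and likewise for $L_s$. Combining this with (2.5) and (6.2), for almost every large $s$,
$$\begin{aligned}\mathcal E(s)&\le\int_{\mathcal G_s}\frac{(w_a)_+^2}{f_L}\,dS_{K_s}+\int_{\mathcal G_s}\frac{(w_a)_-^2}{f_K}\,dS_{L_s}\\&\le(1+o(1))\,ms\,R^mI(s)\le\Big(\frac m{m+1}+o(1)\Big)s\,\Delta(s).\end{aligned}\tag{6.5}$$

*Step 4: the contradiction.* By (6.4), (6.5) and the choice of $\delta$, there is $q>2$ with $\mathcal E'\ge q\,\mathcal E/s$ for almost every large $s$. Hence $\mathcal E(s)\ge cs^q$ for some $c>0$, which contradicts (6.3).

This proves uniqueness. Together with Section 2 and Propositions 4.1 and 4.2, it proves Theorem A. ∎

## 7. Proof of Theorem B

Write the solution as the graph of a convex function $u(\cdot,t)$ over $\Omega$. Let $u_\Omega$ be the translator with $\min u_\Omega=0$. Its speed $\lambda$ is given by
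$$\lambda^{1/\alpha}|\Omega|=\int_{\mathbb R^n}g(p)\,dp,\qquad g(p)=(1+|p|^2)^{-(n+2-1/\alpha)/2}.$$
We use two results of [CCD1], both proved there for all $\alpha>1/2$ without the additional assumptions. Let $\Omega'\Subset\Omega$.

- For large $t$, $u$ is smooth on $\Omega'$. Its gradient is bounded there, and its principal curvatures are bounded above and below by positive constants, uniformly in $t$ [CCD1, Corollary 4.5].
- The function $t^\gamma u_t$ is nondecreasing in $t$, where $\gamma=n\alpha/(1+n\alpha)$ [CCD1, Proposition 3.2].

Compare $u$ with the translators over slightly larger and slightly smaller homothetic copies of $\Omega$, as in the proof of [CCD1, Proposition 3.3]. For every small $\varepsilon>0$,
$$(1-\varepsilon)\lambda t-C\le u(x,t)\le(1+\varepsilon)\lambda t+C\qquad\text{on }\Omega',$$
with $C$ independent of $t$. Hence $u/t\to\lambda$ locally uniformly.

For $a>1$, the monotonicity of $t^\gamma u_t$ gives
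$$a^{-\gamma}\,\frac{u(x,t)-u(x,t/a)}{t-t/a}\le u_t(x,t)\le a^{\gamma}\,\frac{u(x,at)-u(x,t)}{at-t}.$$
Let $t\to\infty$ and then $a\downarrow1$. We obtain $u_t\to\lambda$ locally uniformly.

Fix $x_0\in\Omega$. By the curvature bounds and parabolic regularity, every sequence $t_j\to\infty$ has a subsequence along which $u(\cdot,t_j)-u(x_0,t_j)$ converges in $C^\infty_{\rm loc}(\Omega)$ to a convex function $u_\infty$. The flow equation $u_t^{1/\alpha}=g(Du)\det D^2u$ gives
$$g(Du_\infty)\det D^2u_\infty=\lambda^{1/\alpha}.$$
Integrating over $\Omega$ yields $\int_{Du_\infty(\Omega)}g=\int_{\mathbb R^n}g$, so $Du_\infty(\Omega)$ has full measure. By Urbas's uniqueness theorem [U], a convex solution with this property equals $u_\Omega$ plus a constant.

Since $u_\Omega$ has a strict interior minimum, convexity gives $u(\cdot,t)-\inf u(\cdot,t)\to u_\Omega$ in $C^\infty_{\rm loc}(\Omega)$. ∎
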